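\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{On Parisi measures and the speed of optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the Hamiltonian of a mixed $p$-spin model can be maximized from its gradient. First, the best energy that can be reached in $K$ adaptive rounds of $o(N)$ gradient evaluations, with unlimited computation between rounds, is given by a $K$-step Parisi formula. One evaluation per round is enough to approach it. Next, in the Sherrington-Kirkpatrick model this energy misses the ground state energy by $(1+o(1))(\int_0^1\sqrt{\gamma})^2/(2K)$, where $\gamma$ is the distribution function of the zero temperature Parisi measure. Thus accuracy $\varepsilon$ costs order $1/\varepsilon$ matrix-vector products, and the acceleration available for eigenvectors is impossible. Finally, we identify the optimal step sizes and extend the lower bound to polynomially small $\varepsilon$. The corresponding rate is obtained for all spherical mixed $p$-spin models.
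\end{abstract}

\section{Introduction and main results}\label{intro}

The Parisi measure is the order parameter of a mean field spin glass. Auffinger and Chen \cite{AC15} proved its basic qualitative properties and gave evidence for full replica symmetry breaking. For the Sherrington-Kirkpatrick (SK) model this prediction is now a theorem. It is due to Lopatto \cite{Lop} at positive temperature and, after \cite{ACZ}, to H.-B. Chen \cite{Chen} at zero temperature; see also \cite{OAI}. Its best known consequence is algorithmic. By the work of Montanari \cite{Mon} and of El Alaoui, Montanari and Sellke \cite{AMS}, which followed Subag \cite{Sub}, message passing finds near ground states of the SK model.

In this paper we show that the Parisi measure also gives the exact cost of finding them.

Let $\Sigma_N=\{-1,+1\}^N$. For $x,y\in\R^N$ we use the normalization $\la x,y\ra=N^{-1}\sum_ix_iy_i$ and $\|x\|^2=\la x,x\ra$. The Hamiltonian is
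$$
H_N(x)=\sum_{p\geq2}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^Ng_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p},
$$
with independent standard Gaussian coefficients. We assume that $\xi(u)=\sum_p\beta_p^2u^p$ is a nonzero polynomial. Then $\e H_N(x)H_N(y)=N\xi(\la x,y\ra)$. The SK model is $\xi(u)=u^2/2$. In that case $\nabla H_N(x)$ is the product of a GOE matrix with $x$.

An {\it algorithm with $K$ rounds and $d$ queries} has fixed budgets $d_1,\dots,d_K\geq1$ with sum $d$. In round $k$ it chooses $d_k$ points of $\R^N$ and receives $H_N$ and $\nabla H_N$ at these points. After round $K$ it outputs $\sigma\in\Sigma_N$. Each choice is an arbitrary measurable function of the earlier answers and of independent randomness. We assume no stability and no bound on running time.

We recall the Parisi functional at zero temperature. Let $\mathcal L$ be the set of right continuous $\gamma:(0,1)\to[0,\infty)$ such that $\xi''\gamma$ is integrable and has bounded variation on $(0,T]$ for each $T<1$. For $\gamma\in\mathcal L$, let $\Phi$ solve
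\begin{equation}\label{pde}
\partial_t\Phi=-\frac{\xi''(t)}2\left(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\right),\qquad\Phi(1,x)=|x|,
\end{equation}
and set
$$
\cP(\gamma)=\Phi(0,0)-\frac12\int_0^1t\,\xi''(t)\gamma(t)\,dt.
$$
The ground state energy $\lim_N N^{-1}\max_{\Sigma_N}H_N$ is the minimum of $\cP$ over nondecreasing $\gamma$ \cite{AC17}. The minimizer is the distribution function of the zero temperature Parisi measure.

Let $W$ be a Brownian motion run so that $\e W_t^2=\xi'(t)$, and define
\begin{equation}\label{sde}
dX_t=\xi''(t)\gamma(t)\partial_x\Phi(t,X_t)\,dt+dW_t,\qquad X_0=0,\qquad M_t=\partial_x\Phi(t,X_t).
\end{equation}
We call $\gamma\in\mathcal L$ {\it marginal} if
\begin{equation}\label{marg}
\e M_t^2=t\quad\mbox{for all }0\leq t<1.
\end{equation}
For a Parisi measure, this identity holds at each point of the support; see \cite[Theorem 5]{AC15} and, at zero temperature, \cite[Proposition 3.2]{Chen}. In the SK model the support is $[0,1)$ by \cite[Theorem 1.3]{Chen}. Hence {\it the order parameter of the SK model is marginal.} For a general mixture, any minimizer of $\cP$ over all of $\mathcal L$ is marginal, and message passing reaches every energy below $\cP(\gamma)$ \cite{AMS}. For even mixtures, Lipschitz algorithms cannot do better \cite{HS}.

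These results do not say how many rounds are needed. Recently Herman, Chakrabarti, Kim and Ozgul \cite{HCKO} showed that $O(1/\varepsilon)$ matrix-vector products give accuracy $\varepsilon$ in the SK model. They left open whether this is optimal. For the same quadratic form on the sphere, the Lanczos method needs only $O(1/\sqrt\varepsilon)$ products. We are led to three questions.
\begin{itemize}
\item[$(Q1)$] What is the best energy that can be reached in $K$ rounds?
\item[$(Q2)$] How fast does it converge as $K\to\infty$? Can message passing be accelerated?
\item[$(Q3)$] How should the rounds be used?
\end{itemize}

Our first theorem answers $(Q1)$ for every mixture. A {\it schedule} is a sequence $q$ with $0=q_0\leq q_1\leq\dots\leq q_K\leq q_{K+1}=1$. Throughout the paper,
$$
I_k=[q_{k-1},q_k],\qquad\delta_k=q_k-q_{k-1},\qquad\ell_k=\xi'(q_k)-\xi'(q_{k-1}).
$$
For $\lambda\in[0,\infty)^K$, start from $F_K(y)=|y|$ and define
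\begin{equation}\label{rec}
F_{k-1}(y)=\sup_{u\in\R}\Big(\e F_k\big(y+\lambda_ku+\sqrt{\ell_k}\,z\big)-\frac{\lambda_ku^2}2\Big),
\end{equation}
where $z$ is standard Gaussian. Set
\begin{equation}\label{EK}
\cP_K(q,\lambda)=F_0(0)-\frac12\sum_{k=1}^K\lambda_kq_k,\qquad E_K=\max_q\,\inf_\lambda\,\cP_K(q,\lambda).
\end{equation}
Each $F_k$ is $1$-Lipschitz. Therefore $\cP_K$ is continuous in $q$, and the maximum is attained.

\begin{theorem}\label{thm1}
Let $K\geq1$ and $\eta>0$.
\begin{itemize}
\item[$(i)$] There is $c>0$ such that, for large $N$, every algorithm with $K$ rounds and $d\leq cN$ queries satisfies
$$\p\big(H_N(\sigma)\geq N(E_K+\eta)\big)\leq e^{-cN}.$$
\item[$(ii)$] There is an algorithm with $K$ rounds and one query per round such that $\p(H_N(\sigma)\geq N(E_K-\eta))\to1$.
\end{itemize}
\end{theorem}

In particular, $o(N)$ parallel queries are worth no more than one. The next theorem is our main result and answers $(Q2)$.

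\begin{theorem}\label{thm2}
Suppose that $\gamma$ is marginal. Then
\begin{equation}\label{rate}
\lim_{K\to\infty}K\big(\cP(\gamma)-E_K\big)=\frac{\Lambda^2}2,\qquad\mbox{where}\quad\Lambda=\int_0^1\sqrt{\xi''(t)\gamma(t)}\,dt\in(0,\infty).
\end{equation}
\end{theorem}

\begin{example}[the SK model]\rm
Here $\cP(\gamma)$ is the ground state energy. Let $N\to\infty$ and then $\varepsilon\to0$. The least number of matrix-vector products needed to come within $\varepsilon N$ of the maximum of $H_N$ is
$$
\frac{1+o(1)}{2\varepsilon}\Big(\int_0^1\sqrt{\gamma(t)}\,dt\Big)^2.
$$
So the order of the number of products in \cite{HCKO} is optimal.
\end{example}

The loss in \eqref{rate} comes from a delay. The field created by a move of the algorithm is seen only in the next round, so the norm of the iterate runs one step ahead of the field that drives it. The function $\xi''\gamma$ is the Lagrange multiplier of \eqref{marg}, and it prices this lead.

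In the algorithm of Theorem \ref{thm1}, $q_k$ is the squared norm of the $k$th query. The answer to $(Q3)$ is that these numbers should be equally spaced for the length element $\sqrt{\xi''\gamma}\,dt$.

\begin{theorem}\label{thm3}
Suppose that $\gamma$ is marginal, and let $q^K$ be any maximizer in \eqref{EK}. Then
$$
\lim_{K\to\infty}\max_{k\leq K}\Big|\int_0^{q_k^K}\sqrt{\xi''(t)\gamma(t)}\,dt-\frac{k\Lambda}K\Big|=0.
$$
\end{theorem}

If we give up the sharp constant, the number of rounds may grow with $N$.

\begin{theorem}\label{thm4}
Suppose that $\gamma$ is marginal. There is $c>0$ such that, for all $N$ and $K$, every algorithm with $K$ rounds and $d\leq cN/(K^2\log 2K)$ queries satisfies
$$
\p\Big(\frac{H_N(\sigma)}N\geq\cP(\gamma)-\frac cK\Big)\leq\frac1c\exp\Big(-\frac{cN}{K^2}\Big).
$$
\end{theorem}

\begin{example}[the SK model, vanishing $\varepsilon$]\rm
Take $d=K$. For a suitable constant $C$, the energy $N(\cP(\gamma)-\varepsilon)$ requires order $1/\varepsilon$ products whenever $\varepsilon\geq C(\log N/N)^{1/3}$.
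\end{example}

Let us state what is not proved. Our bounds concern access to $H_N$ through its values and gradients, not all polynomial time algorithms. Theorem \ref{thm4} does not reach the accuracy $N^{-1/2}\log N$ allowed in \cite{HCKO}. For Ising mixtures other than the SK model, Theorems \ref{thm2}--\ref{thm4} assume that a marginal $\gamma$ exists, as the algorithm of \cite{AMS} does.

Several of our tools are borrowed. Conditioning on past queries goes back to Bolthausen \cite{Bol}. Query lower bounds for eigenvectors were proved in \cite{SER}, and the optimality of message passing at each fixed number of steps was proved for estimation problems in \cite{CMW}. The control representation of \eqref{pde} is from \cite{AC15b}. Its duality with a problem over martingales is from \cite{AMS}, and the Legendre transform of $\Phi$ is used in \cite{CPS,JSS}. Our algorithm completes each answer to an exact Gaussian vector as in Reeves \cite{Ree}, and follows the diffusion \eqref{sde} between queries as in \cite{HCKO}.

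Section \ref{sec:pde} collects what we need about the Parisi PDE. Section \ref{sec:alg} reduces algorithms to a problem for a single spin. Theorems \ref{thm1}--\ref{thm4} are proved in Section \ref{sec:proofs}, and Section \ref{sec:sph} treats spherical models. The letter $C$ denotes constants that do not depend on $N$ or $K$.

\section{The Parisi PDE at zero temperature}\label{sec:pde}

Fix $\gamma\in\mathcal L$. We use the following known facts; see \cite[Section 6]{AMS} and, for the SK model, \cite[Section 3.1]{Chen}. The function $\Phi(t,\cdot)$ is convex and $1$-Lipschitz. Its difference with $|\cdot|$ is bounded and tends to zero uniformly as $t\to1$. For $T<1$ and $j\geq1$, the derivative $\partial_x^j\Phi$ is bounded and continuous on $[0,T]\times\R$. It\^o's formula applies there to $\Phi$ and to these derivatives. With $a_t=\partial_x^2\Phi(t,X_t)$ and $b_t=\partial_x^3\Phi(t,X_t)$, it gives
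\begin{equation}\label{ito}
\begin{gathered}
d\Phi(t,X_t)=\tfrac12\xi''\gamma M_t^2\,dt+M_t\,dW_t,\\
dM_t=a_t\,dW_t,\qquad da_t=-\xi''\gamma a_t^2\,dt+b_t\,dW_t.
\end{gathered}
\end{equation}

The same formulas hold for the diffusion started at any $(t,x)$, and its law at later times has full support by Girsanov's theorem. The last formula gives $\partial_x^2\Phi(t,x)\geq\e a_T>0$ for $t<T<1$. Hence $\partial_x\Phi(t,\cdot)$ is an increasing bijection from $\R$ to $(-1,1)$.

Write $\Gamma(s,t)=\int_s^t\xi''\gamma$. For $|m|\leq1$, define
$$
\Phi^*(t,m)=\sup_y\big(my-\Phi(t,y)\big),\qquad G_t(m,y)=\Phi^*(t,m)+\Phi(t,y)-my\geq0.
$$

\begin{lemma}\label{lem1}
For $0\leq s\leq t\leq1$, $y,u\in\R$ and $|m|\leq1$,
\begin{gather}
\e\Phi\big(t,y+\Gamma(s,t)u+W_t-W_s\big)\leq\Phi(s,y)+\tfrac12\Gamma(s,t)u^2,\label{control}\\
\Phi(s,y)\geq|y|+\tfrac12\Gamma(s,1),\qquad\Phi^*(s,m)\leq-\tfrac12\Gamma(s,1).\label{top}
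\end{gather}
If $t\leq T<1$ and $L_T$ is the supremum of $\partial_x^2\Phi$ on $[0,T]\times\R$, then
\begin{equation}\label{strong}
G_t(m,y)\geq\frac{(m-\partial_x\Phi(t,y))^2}{2L_T}.
\end{equation}
\end{lemma}

\begin{proof}
Along the process $r\mapsto y+\Gamma(s,r)u+W_r-W_s$, the drift of $\Phi$ is $\xi''\gamma(u\partial_x\Phi-\frac12(\partial_x\Phi)^2)\leq\frac12\xi''\gamma u^2$. This gives \eqref{control}, the case $t=1$ following by continuity. For \eqref{top}, take $t=1$, let $u=\pm1$ be the sign of $y$, and apply Jensen's inequality. For \eqref{strong}, insert the bound $\Phi(t,y+v)\leq\Phi(t,y)+v\partial_x\Phi(t,y)+L_Tv^2/2$ into the definition of $\Phi^*$ and optimize over $v$.
\end{proof}

\begin{proposition}\label{prop1}
Suppose that $\gamma$ is marginal, and let $\chi(t)=\e a_t$.
\begin{itemize}
\item[$(i)$] The function $\gamma$ is continuous and strictly positive on $(0,1)$.
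\item[$(ii)$] On $(0,1)$ we have $\xi''(t)\e a_t^2=1$, $0\leq\chi\leq(\xi'')^{-1/2}$ and $\chi'=-\gamma$.
\item[$(iii)$] $\cP(\gamma)=\int_0^1\chi\xi''$.
\end{itemize}
\end{proposition}

\begin{proof}
Differentiating \eqref{marg} gives $\xi''\e a_t^2=1$. The rest of $(ii)$ follows from the Cauchy-Schwarz inequality and \eqref{ito}.

For $(i)$ we differentiate once more, as in the proof of \cite[Theorem 2]{AC15}. By \eqref{ito}, the derivative of $\e a_t^2$ is $\xi''(\e b_t^2-2\gamma\,\e a_t^3)$. Therefore
$$
\gamma(t)=\frac{\e b_t^2+\xi'''(t)/\xi''(t)^3}{2\,\e a_t^3}
$$
for almost every $t$, and for every $t\in(0,1)$ by right continuity. The right side is continuous. It is positive because $\partial_x^2\Phi(t,\cdot)$ is not constant and $X_t$ has full support.

For $(iii)$, we have $\Phi^*(t,M_t)=M_tX_t-\Phi(t,X_t)$. Using \eqref{sde}, \eqref{marg} and \eqref{ito},
$$
\e\Phi^*(t,M_t)=\int_0^t\chi\xi''+\frac12\int_0^ts\,\xi''(s)\gamma(s)\,ds-\Phi(0,0).
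$$
As $t\to1$, the function $\Phi^*(t,\cdot)$ tends to zero uniformly on $[-1,1]$.
\end{proof}

\section{Gradient algorithms and the $K$-step functional}\label{sec:alg}

Consider an algorithm with $K$ rounds and $d<N$ queries. Put $n_k=d_1+\dots+d_k$ and $n_{K+1}=d+1$. By the Gram-Schmidt procedure, adding vectors when necessary, we obtain $e_1,\dots,e_{d+1}$, orthonormal for $\la\cdot,\cdot\ra$, with the following properties. The space $V_k=\mathrm{span}(e_j:j\leq n_k)$ contains the queries of the first $k$ rounds, and $V_{K+1}$ contains $\sigma$. Let $\Pi_k$ be the orthogonal projection on $V_k$, with $V_0=\{0\}$.

Let $\zeta_1,\dots,\zeta_K$ be standard Gaussian vectors in $\R^N$, independent of each other and of everything above. Let $\cG_k$ be generated by the randomness of the algorithm, by $\zeta_1,\dots,\zeta_k$, and by the restrictions of $\nabla H_N$ to $V_1,\dots,V_k$. These restrictions also determine $H_N$ on $V_k$. All we use about the algorithm is that $e_j$ is $\cG_{k-1}$-measurable for $j\leq n_k$.

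For a deterministic unit vector $b\in\R^{d+1}$, set
$$
x_k=\sum_{j\leq n_k}b_je_j,\qquad x=x_{K+1},\qquad q_k=\|x_k\|^2.
$$
Then $q$ is a deterministic schedule. For $k\leq K$, define $Z_k=\zeta_k$ if $\ell_k=0$, and otherwise
\begin{equation}\label{Zk}
Z_k=\ell_k^{-1/2}(I-\Pi_k)\big(\nabla H_N(x_k)-\nabla H_N(x_{k-1})\big)+\Pi_k\zeta_k.
\end{equation}

\begin{lemma}\label{lem2}
Each $Z_k$ is $\cG_k$-measurable and is a standard Gaussian vector independent of $\cG_{k-1}$. Moreover, for $\eta>0$,
\begin{equation}\label{expand}
\p\Big(\Big|\frac{H_N(x)}N-\sum_{k=1}^K\sqrt{\ell_k}\la Z_k,x\ra\Big|>\eta\Big)\leq4e^{-N\eta^2/C}.
\end{equation}
\end{lemma}

\begin{proof}
First let $V$ be a deterministic subspace, let $y\in\R^N$, and let $y'$ be the projection of $y$ on $V$. Consider the variables
$$
\frac{H_N(y)-H_N(y')}N-\la\nabla H_N(y'),y-y'\ra\qquad\mbox{and}\qquad\Pi\big(\nabla H_N(y)-\nabla H_N(y')\big),
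$$
where $\Pi$ projects on a subspace orthogonal to $V$ and $y$. For any $v$ and $y$ we have
\begin{gather*}
\e\,\partial_iH_N(v)H_N(y)=\xi'(\la v,y\ra)y_i,\\
\e\,\partial_iH_N(v)\partial_jH_N(y)=\xi'(\la v,y\ra)1_{\{i=j\}}+\xi''(\la v,y\ra)y_iv_j/N.
\end{gather*}
It follows that both variables are uncorrelated with $\nabla H_N(v)$ for all $v\in V$. The first has variance at most $(\xi(\|y\|^2)-\xi(\|y'\|^2))/N$. The second has covariance $(\xi'(\|y\|^2)-\xi'(\|y'\|^2))\Pi$.

Revealing $\nabla H_N$ on a subspace amounts to revealing an orthogonal projection of the Gaussian vector $(g_{i_1,\dots,i_p})$. Each $V_k$ is chosen before this is done. By induction, given $\cG_{k-1}$, the unrevealed component of that vector is standard Gaussian. So the computation above applies conditionally on $\cG_{k-1}$, with $V=V_{k-1}$, $y=x_k$ and $y'=x_{k-1}$. This proves the claim on $Z_k$. It also shows that
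$$
R_k=\frac{H_N(x_k)-H_N(x_{k-1})}N-\la\nabla H_N(x_{k-1}),x_k-x_{k-1}\ra,\qquad1\leq k\leq K+1,
$$
are independent centered Gaussian variables with total variance at most $\xi(1)/N$.

The increment $x_k-x_{k-1}$ is orthogonal to $V_j$ for $j<k$, and $\nabla H_N(0)=0$. Hence
$$\la\nabla H_N(x_{k-1}),x_k-x_{k-1}\ra=\sum_{j<k}\sqrt{\ell_j}\la Z_j,x_k-x_{k-1}\ra.$$
Summing over $k$,
$$
\frac{H_N(x)}N=\sum_{j\leq K}\sqrt{\ell_j}\la Z_j,x\ra-\sum_{j\leq K}\sqrt{\ell_j}\la Z_j,x_j\ra+\sum_{k\leq K+1}R_k.
$$
Since $x_j$ is $\cG_{j-1}$-measurable, the middle sum is a centered Gaussian variable with variance at most $\xi'(1)/N$. This gives \eqref{expand}.
\end{proof}

We also use the standard bound on the operator norm of a Gaussian tensor. It implies that, with probability at least $1-Ce^{-N}$,
\begin{equation}\label{lip}
|H_N(y)-H_N(y')|\leq CN\|y-y'\|\qquad\mbox{whenever }\|y\|,\|y'\|\leq1.
\end{equation}

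\begin{proposition}\label{prop2}
Suppose that for every schedule $q$ there is $\lambda$ with $\sum_k\lambda_k\leq L$ and $\cP_K(q,\lambda)\leq E$. Then for $0<\eta<1$, every algorithm with $K$ rounds and $d<N$ queries satisfies
$$
\p\Big(\frac{H_N(\sigma)}N>E+C(1+L)\eta\Big)\leq C(3/\eta)^{d+1}e^{-N\eta^2/C},
$$
where $C$ depends only on $\xi$.
\end{proposition}

\begin{proof}
Fix $b$, and choose $\lambda$ for its schedule. Set
$$
Y_k=\sum_{j\leq k}\big(\sqrt{\ell_j}Z_j+\lambda_jx_j\big),\qquad A_k=\frac1N\sum_{i=1}^NF_k(Y_{k,i}).
$$
Taking $u=x_{k,i}$ in \eqref{rec} gives $\e[A_k|\cG_{k-1}]\leq A_{k-1}+\lambda_kq_k/2$. As a function of $Z_k$, the variable $A_k$ is $\sqrt{\ell_k/N}$-Lipschitz for the Euclidean norm. By Gaussian concentration, the martingale $\sum_k(A_k-\e[A_k|\cG_{k-1}])$ is sub-Gaussian with variance parameter $\xi'(1)/N$. So, outside an event of probability $Ce^{-N\eta^2/C}$,
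\begin{equation}\label{AK}
A_K\leq F_0(0)+\frac12\sum_k\lambda_kq_k+\eta,\qquad\|Y_K\|\leq C+L,
\end{equation}
and the error in \eqref{expand} is at most $\eta$.

Take a union bound over an $\eta$-net of the unit sphere of $\R^{d+1}$ with at most $(3/\eta)^{d+1}$ points, and assume \eqref{lip}. Some $b$ in the net has $\|\sigma-x\|\leq\eta$. For this $b$, since $\sigma\in\Sigma_N$ and $\la x,x_k\ra=q_k$,
$$
A_K\geq\la\sigma,Y_K\ra\geq\sum_k\sqrt{\ell_k}\la Z_k,x\ra+\sum_k\lambda_kq_k-(C+L)\eta.
$$
Together with \eqref{expand}, \eqref{lip} and \eqref{AK}, this gives $H_N(\sigma)/N\leq\cP_K(q,\lambda)+C(1+L)\eta$.
\end{proof}

We now introduce the dual problem. A {\it $K$-step scheme} consists of a schedule $q$, a filtration $(\cF_k)_{0\leq k\leq K}$, standard Gaussian variables $z_1,\dots,z_K$ and a martingale $(m_k)_{0\leq k\leq K}$ with values in $[-1,1]$. We require that $z_k$ is $\cF_k$-measurable and independent of $\cF_{k-1}$, and that
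\begin{equation}\label{lead}
\e m_{k-1}^2\geq q_k,\qquad1\leq k\leq K.
\end{equation}
The {\it value} of the scheme is $\sum_{k\leq K}\sqrt{\ell_k}\,\e m_Kz_k$. The shift of index in \eqref{lead} is the delay described in Section \ref{intro}.

\begin{proposition}\label{prop3}
Let $q$ be a schedule. Every scheme with schedule $q$ has value at most $\inf_\lambda\cP_K(q,\lambda)$. For every $\eta>0$, some scheme whose schedule is within $\eta$ of $q$ has value at least $\inf_\lambda\cP_K(q,\lambda)-\eta$.
\end{proposition}

\begin{proof}
Put $w=\sum_k\sqrt{\ell_k}z_k$. By dynamic programming, on any filtration as above,
$$
F_0(0)=\sup_u\ \e\Big(\Big|w+\sum_k\lambda_ku_k\Big|-\frac12\sum_k\lambda_ku_k^2\Big),
$$
where $u_k$ ranges over bounded $\cF_{k-1}$-measurable variables. Write the absolute value as a supremum over $m_K\in[-1,1]$. For a given $m_K$, the best $u_k$ is $m_{k-1}=\e[m_K|\cF_{k-1}]$. Thus
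\begin{equation}\label{lagr}
\cP_K(q,\lambda)=\sup_m\Big(\e m_Kw+\frac12\sum_k\lambda_k(\e m_{k-1}^2-q_k)\Big),
\end{equation}
the supremum being over martingales in $[-1,1]$. This proves the first claim.

Consider the set of vectors $(\e m_Kw,\e m_0^2,\dots,\e m_{K-1}^2)$, as the filtration and the martingale vary. It is convex, because two choices can be mixed by a coin in $\cF_0$. It contains $(0,1,\dots,1)$, so for $\eta'>0$ the constraints $\e m_{k-1}^2\geq q_k-\eta'$ are strictly feasible. By Lagrange duality and \eqref{lagr}, the supremum of $\e m_Kw$ under these constraints is at least $\inf_\lambda\cP_K(q,\lambda)$. A feasible martingale gives a scheme with schedule $(\max(q_k-\eta',0))_{k\leq K}$. Its value differs from $\e m_Kw$ by an amount that tends to zero with $\eta'$, uniformly in $m$.
\end{proof}

\begin{proposition}\label{prop4}
For every $K$-step scheme there is an algorithm with at most $K$ queries, one per round, such that $H_N(\sigma)/N$ converges in probability to the value of the scheme.
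\end{proposition}

\begin{proof}
Adding independent randomness to $\cF_K$, we may round $m_K$ without bias and assume that $m_K=\pm1$. We first construct orthogonal variables $v_k\in L^2(\cF_{k-1})$ with
\begin{equation}\label{vk}
\e v_k^2=\e m_Kv_k=\delta_k.
\end{equation}
Given $v_1,\dots,v_{k-1}$, the variable $r=m_{k-1}-\sum_{j<k}v_j$ is orthogonal to them, and $\e r^2=\e m_{k-1}^2-q_{k-1}\geq\delta_k$. If $\delta_k=0$, set $v_k=0$. Otherwise let $\theta=\delta_k/\e r^2$ and
$$v_k=\theta r+\sqrt{\delta_k(1-\theta)}\,z_k',$$
where $z_k'$ is a new independent standard Gaussian variable added to $\cF_0$. Then \eqref{vk} holds. Steps with $\delta_k=0$ do not contribute to the value, and we delete them.

The algorithm builds $N$ independent copies of $(v_1,z_1,\dots,v_K,z_K,m_K)$, one at each site. In round $k$ it does the following.
\begin{enumerate}
\item At each site it samples $v_k$ from its conditional law given the earlier variables at that site. This gives a vector $\mathbf v_k\in\R^N$.
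\item It obtains $e_k$ from $\mathbf v_k$ by the Gram-Schmidt procedure, and queries $x_k=x_{k-1}+\sqrt{\delta_k}e_k$.
\item It draws $\zeta_k$, computes $Z_k$ from \eqref{Zk}, and uses the coordinates of $Z_k$ as the copies of $z_k$.
\end{enumerate}
At the end it samples $m_K$ at each site from its conditional law and outputs the resulting vector $\sigma$. By Lemma \ref{lem2}, the copies are independent and have the right law.

By \eqref{vk} and the law of large numbers, $\|\mathbf v_k-\sqrt{\delta_k}e_k\|\to0$ and $\la\sigma,e_k\ra\to\sqrt{\delta_k}$ in probability. Hence $\|\sigma-x\|\to0$, where $x$ corresponds to $b=(\sqrt{\delta_1},\dots,\sqrt{\delta_{K+1}})$. Also $\la\sigma,Z_k\ra\to\e m_Kz_k$. We conclude by \eqref{expand} and \eqref{lip}.
\end{proof}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2}, \ref{thm3} and \ref{thm4}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm1}}

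Part $(ii)$ follows from Propositions \ref{prop3} and \ref{prop4}. For $(i)$, the set of schedules is compact and $\cP_K(\cdot,\lambda)$ is continuous. So there is a finite set of vectors $\lambda$ such that every $q$ satisfies $\cP_K(q,\lambda)<E_K+\eta/2$ for one of them. Apply Proposition \ref{prop2} with a sufficiently fine net, and then choose $c$ small. \qed

\subsection{Proofs of Theorems \ref{thm2} and \ref{thm3}}

We begin with the choice of a good schedule. The following lemma will also be used for spherical models.

\begin{lemma}\label{lem3}
Let $\chi$ be a $C^1$ function on $(0,1)$ with $0\leq\chi\leq(\xi'')^{-1/2}$ and $\chi'=-\gamma\leq0$. Let $\Lambda=\int_0^1\sqrt{\xi''\gamma}$. There are strictly increasing schedules such that, with $\chi_k=\ell_k^{-1}\int_{I_k}\chi\xi''$,
$$
\sum_{k=1}^K\sqrt{\ell_k\ell_{k+1}}\,\chi_{k+1}\geq\int_0^1\chi\xi''-\frac{\Lambda^2+o(1)}{2K}.
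$$
\end{lemma}

\begin{proof}
We use the variable $s=\xi'(t)$ and write $\tilde\chi(s)=\chi(t)$ and $g=-\tilde\chi'$. Then $\int\sqrt g\,ds=\Lambda$. Since $\xi''\geq\xi'$ on $[0,1]$, we have $\tilde\chi(s)\leq s^{-1/2}$.

Let $r_1=\xi'(1)^{1/4}$, and let $\rho$ be a smooth, strictly positive probability density on $[0,r_1]$. Let $\psi$ be the inverse of its distribution function, and put $\varphi=\psi^4$. With $n=K+1$, define the schedule by $\xi'(q_k)=\varphi(k/n)$. Setting $\ell_0=0$, the loss that we must bound is
$$
S_n=\sum_{k=1}^n\chi_k\big(\ell_k-\sqrt{\ell_{k-1}\ell_k}\big).
$$
Because $|\varphi''(y)|\leq Cy^2$ and $\varphi(y)\geq y^4/C$, we have
$$
\big|\ell_k-\sqrt{\ell_{k-1}\ell_k}\big|\leq|\ell_k-\ell_{k-1}|\leq\frac{Ck^2}{n^4},\qquad\chi_k\leq\frac2{\sqrt{\varphi(k/n)}}\leq\frac{Cn^2}{k^2}.
$$
So each term of $S_n$ is $O(n^{-2})$. If $k/n\to y\in(0,1)$, then $n^2$ times the $k$th term tends to $\frac12\tilde\chi(\varphi(y))\varphi''(y)$. By dominated convergence and integration by parts,
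\begin{align*}
\lim_n2nS_n&=\int_0^1\tilde\chi(\varphi)\varphi''=\int_0^1g(\varphi)(\varphi')^2+\chi(1-)\varphi'(1)\\
&=\int_0^{r_1}\frac{h(r)}{\rho(r)}\,dr+\frac{4r_1^3\chi(1-)}{\rho(r_1)},\qquad\mbox{where }h(r)=16r^6g(r^4).
\end{align*}
There is no boundary term at zero, since $\tilde\chi(\varphi(y))\varphi'(y)\leq Cy$.

Taking $\rho$ constant shows that $h$ is integrable. Also $\int\sqrt h\,dr=\Lambda$. For the density proportional to $\sqrt h+\eta$, the last integral is at most $\Lambda(\Lambda+\eta r_1)$. Approximate this density in $L^1$ by smooth densities that are bounded below uniformly and whose values at $r_1$ tend to infinity. Then let $\eta\to0$. The limit above becomes smaller than any number exceeding $\Lambda^2$, and a diagonal argument finishes the proof.
\end{proof}

From now on $\gamma$ is marginal. For a schedule $q$ we write
$$
\Gamma_k=\Gamma(q_{k-1},q_k),\qquad\omega_k=\int_{I_k}\sqrt{\xi''\gamma}.
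$$
We call a scheme {\it interior} if $q_K<1$ and $|m_K|$ is bounded by a constant smaller than one. The next proposition is the main step.

\begin{proposition}\label{prop5}
Consider interior $K$-step schemes with values $\cP(\gamma)-\varepsilon_K$, where $\varepsilon_K\to0$ as $K\to\infty$. Then $\max_{k\leq K+1}\delta_k\to0$. Moreover, for each $T\in(1/2,1)$,
$$
\varepsilon_K\geq\frac{1-o(1)}2\sum_{k\in J}\omega_k^2,\qquad\mbox{where }J=\{k:I_k\subset[1-T,T]\}.
$$
\end{proposition}

\begin{proof}
Add an independent Brownian bridge to the filtration at each step. We may then assume that $W$ is defined on $[0,q_K]$ with $W_{q_k}-W_{q_{k-1}}=\sqrt{\ell_k}z_k$, and that its increments on $I_k$ are $\cF_k$-measurable and independent of $\cF_{k-1}$. Let $X$ and $M$ be given by \eqref{sde} for this $W$. Define $y_k$ by $\partial_x\Phi(q_{k-1},y_k)=m_{k-1}$. It is bounded and $\cF_{k-1}$-measurable, and
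\begin{equation}\label{leg}
\Phi^*(q_{k-1},m_{k-1})=m_{k-1}y_k-\Phi(q_{k-1},y_k).
\end{equation}

\smallskip
{\it Step 1: a decomposition of the loss.} Let $\Psi_k=\e\Phi^*(q_k,m_k)-\e m_kW_{q_k}$, and define
$$
r_0=\Psi_0+\Phi(0,0),\qquad r_k=\Psi_k-\Psi_{k-1}-\tfrac12\Gamma_k\e m_{k-1}^2.
$$
Clearly $r_0\geq0$. For $k\geq1$, bound $\Phi^*(q_k,m_k)$ from below by using the point $y_k+\Gamma_km_{k-1}+\sqrt{\ell_k}z_k$ in its definition. By \eqref{control}, \eqref{leg} and the martingale property,
$$
\e\Phi^*(q_k,m_k)\geq\e\Phi^*(q_{k-1},m_{k-1})+\sqrt{\ell_k}\,\e m_kz_k+\tfrac12\Gamma_k\e m_{k-1}^2.
$$
This says that $r_k\geq0$. On the other hand, \eqref{top} gives $\Psi_K\leq-\frac12\Gamma_{K+1}-\cP(\gamma)+\varepsilon_K$. Summing over $k$ and using \eqref{lead}, we obtain
\begin{equation}\label{loss}
\varepsilon_K\geq\sum_{k=0}^Kr_k+\frac12\sum_{k=1}^{K+1}\int_{I_k}(q_k-t)\,\xi''\gamma\,dt.
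\end{equation}
Since $\xi''\gamma$ is continuous and positive on $(0,1)$, this forces $\max_k\delta_k\to0$. Hence also $\max_k\Gamma_k\to0$.

The second sum in \eqref{loss} gives only half of the claimed bound. The other half is in the terms $r_k$.

\smallskip
{\it Step 2: the martingale $m$ is close to $M$.} Put $\Delta_k=\e(m_k-M_{q_k})^2$. For $t\in I_j$ and $j\leq k$ we have $\e m_kM_t=\e m_jM_t$. So \eqref{sde}, \eqref{ito} and the definition of $r_j$ give
\begin{multline*}
\e G_{q_k}(m_k,X_{q_k})=\sum_{j=0}^kr_j\\
+\sum_{j=1}^k\int_{I_j}\Big(\frac12\e(M_t-m_{j-1})^2-\e(m_j-m_{j-1})M_t\Big)\xi''\gamma\,dt.
\end{multline*}
For $t\in I_j$, the increment $M_t-M_{q_{j-1}}$ is centered given $\cF_{j-1}$, and by \eqref{marg} its variance is at most $\delta_j$. Hence the bracket is at most $\frac12\Delta_{j-1}+\frac12\delta_j+\sqrt{\delta_j}$. By \eqref{strong} and \eqref{loss}, uniformly over $k$ with $q_k\leq T$,
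$$
\Delta_k\leq o(1)+L_T\sum_{j=1}^k\Gamma_j\Delta_{j-1}.
$$
Gronwall's inequality gives $\max_{q_k\leq T}\Delta_k\to0$.

\smallskip
{\it Step 3: the variance gained within a step.} Fix $k\in J$. Let $Y$ solve the equation in \eqref{sde} on $I_k$, started from $y_k$. Set
$$
D_t=\partial_x\Phi(t,Y_t)-m_{k-1}=\int_{q_{k-1}}^t\partial_x^2\Phi(s,Y_s)\,dW_s.
$$
The variables $X_t$ are tight, and $\partial_x\Phi$ is continuous on $[0,T]\times\R$ and strictly increasing in $x$. So Step 2 implies that $y_k-X_{q_{k-1}}\to0$ in probability, uniformly in $k\in J$. On $I_k$ we have $|Y_s-X_s|\leq|y_k-X_{q_{k-1}}|+2\Gamma_k$. Since $\partial_x^2\Phi$ is bounded and Lipschitz in $x$, Proposition \ref{prop1}$(ii)$ gives $\xi''(s)\e\,\partial_x^2\Phi(s,Y_s)^2\to1$ uniformly. Therefore
\begin{equation}\label{Dt}
\e D_t^2=(1+o(1))(t-q_{k-1}),\qquad\mbox{uniformly in }k\in J,\ t\in I_k.
\end{equation}

\smallskip
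{\it Step 4: a lower bound for $r_k$.} Let $R=m_k-\partial_x\Phi(q_k,Y_{q_k})$. It is centered given $\cF_{k-1}$. Since $\partial_x\Phi(t,Y_t)$ is a martingale,
$$
\e m_k\partial_x\Phi(t,Y_t)-\frac12\e\,\partial_x\Phi(t,Y_t)^2=\frac12\e m_{k-1}^2+\frac12\e D_t^2+\e RD_t.
$$
We expand $\e G_{q_k}(m_k,Y_{q_k})$ using the equation for $Y$, \eqref{ito} and \eqref{leg}. This yields the identity
$$
r_k=\e G_{q_k}(m_k,Y_{q_k})+\int_{I_k}\Big(\frac12\e D_t^2+\e RD_t\Big)\xi''\gamma\,dt.
$$
Let $B_k=\int_{I_k}\e D_t^2\,\xi''\gamma\,dt$. By \eqref{strong} and the Cauchy-Schwarz inequality,
$$
r_k\geq\frac{\e R^2}{2L_T}+\frac{B_k}2-\sqrt{\Gamma_kB_k\,\e R^2}\geq\frac{1-L_T\Gamma_k}2B_k.
$$
With \eqref{Dt}, this gives for $k\in J$
$$
r_k+\frac12\int_{I_k}(q_k-t)\xi''\gamma\,dt\geq\frac{1-o(1)}2\,\delta_k\Gamma_k\geq\frac{1-o(1)}2\,\omega_k^2.
$$
Insert this into \eqref{loss}, where all other terms are nonnegative.
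\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $0<\Lambda<\infty$ by Proposition \ref{prop1}$(i)$ and the integrability of $\xi''\gamma$.

Take the schedules of Lemma \ref{lem3} for $\chi(t)=\e a_t$. Let $\cF_k$ be generated by $W$ up to time $q_{k+1}$, and set
$$
m_k=M_{q_{k+1}},\qquad z_k=\frac{W_{q_{k+1}}-W_{q_k}}{\sqrt{\ell_{k+1}}},
$$
where $M_1=\lim_{t\to1}M_t$. By \eqref{marg}, this is a scheme. By \eqref{ito}, $\e m_Kz_k=\sqrt{\ell_{k+1}}\chi_{k+1}$. Lemma \ref{lem3} and Propositions \ref{prop1} and \ref{prop3} now give
\begin{equation}\label{upper}
\cP(\gamma)-E_K\leq\frac{\Lambda^2+o(1)}{2K}.
\end{equation}

Conversely, let $q^K$ be a maximizer in \eqref{EK}. Proposition \ref{prop3} provides a scheme with value at least $E_K-K^{-2}$ whose schedule is within $K^{-2}$ of $q^K$. With $\theta=1-K^{-2}$, replace $m_k$ by $\theta m_k$ and $q_k$ by $\theta^2q_k$ for $k\leq K$. The result is an interior scheme. Each $\ell_k$ with $k\leq K$ changes by a factor $1+O(K^{-2})$, and $\sum_k(\e m_Kz_k)^2\leq1$. So the new value is $E_K+O(K^{-2})$.

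The corresponding $\varepsilon_K$ is nonnegative by \eqref{loss} and tends to zero by \eqref{upper}. Thus Proposition \ref{prop5} applies. It shows that $\sum_{k\in J}\omega_k\to\Lambda_T:=\int_{1-T}^T\sqrt{\xi''\gamma}$, and that
\begin{equation}\label{lower}
2K\big(\cP(\gamma)-E_K\big)+o(1)\geq K\sum_{k\in J}\omega_k^2\geq\Big(\sum_{k\in J}\omega_k\Big)^2.
\end{equation}
Let $K\to\infty$ and then $T\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We keep the interior schemes of the last proof. By \eqref{upper} and \eqref{lower},
$$
\Big(\sum_{k\leq K}\Big|\omega_k1_{\{k\in J\}}-\frac\Lambda K\Big|\Big)^2\leq K\sum_{k\leq K}\Big(\omega_k1_{\{k\in J\}}-\frac\Lambda K\Big)^2\leq2\Lambda(\Lambda-\Lambda_T)+o(1).
$$
Also $\sum_{k\notin J}\omega_k\to\Lambda-\Lambda_T$. Letting $T\to1$, we get $\sum_{k\leq K}|\omega_k-\Lambda/K|\to0$. These schedules are within $O(K^{-2})$ of $q^K$, so the claim follows.
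\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

Given a schedule $q$, take $\lambda_k=\Gamma_k$. By \eqref{top}, \eqref{control} and downward induction, $F_k\leq\Phi(q_k,\cdot)-\frac12\Gamma_{K+1}$ for all $k\leq K$. Hence
$$
\cP_K(q,\lambda)\leq\Phi(0,0)-\frac12\sum_{k=1}^{K+1}\Gamma_kq_k=\cP(\gamma)-\frac12\sum_{k=1}^{K+1}\int_{I_k}(q_k-t)\xi''\gamma\,dt.
$$
Let $c_0>0$ be the minimum of $\xi''\gamma$ on $[1/4,3/4]$. The intervals $I_k$ cut $[1/4,3/4]$ into at most $K+1$ pieces, whose squared lengths add up to at least $1/(4(K+1))$. Therefore $\cP_K(q,\lambda)\leq\cP(\gamma)-c_0/(32K)$.

Now apply Proposition \ref{prop2} with $L=\Gamma(0,1)$ and $\eta=c_1/K$, where $c_1>0$ is so small that $C(1+L)c_1\leq c_0/64$. If $c$ is small enough and $d\leq cN/(K^2\log2K)$, then $(3/\eta)^{d+1}\leq e^{N\eta^2/(2C)}$. The theorem follows. \qed

\section{The spherical case}\label{sec:sph}

We now let the output be any $\sigma\in\R^N$ with $\|\sigma\|=1$. Subag's algorithm \cite{Sub} reaches the energy $\int_0^1\sqrt{\xi''}$. The part of the marginal order parameter is played by
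$$
\gamma^s(t)=\frac{\xi'''(t)}{2\xi''(t)^{3/2}}.
$$
By \cite[Theorem 6]{AC15}, this is also the formula for the distribution function of a spherical Parisi measure on any interval in its support. Define
$$
E_K^s=\max\Big\{\sum_{k=1}^K\sqrt{\ell_k}\,\alpha_k\ :\ \sum_{j=k}^K\alpha_j^2\leq1-q_k\mbox{ for }1\leq k\leq K\Big\},
$$
where the maximum is over schedules $q$ and over $\alpha\in\R^K$. No assumption on the mixture is needed here.

\begin{theorem}\label{thm5}
For the spherical model, Theorem \ref{thm1} holds with $E_K^s$ in place of $E_K$. Moreover,
$$
\lim_{K\to\infty}K\Big(\int_0^1\sqrt{\xi''}-E_K^s\Big)=\frac12\Big(\int_0^1\sqrt{\xi''\gamma^s}\Big)^2.
$$
\end{theorem}

\begin{proof}
Fix $b$ as in Lemma \ref{lem2}. Outside an event of exponentially small probability, the Gram matrix of $Z_1,\dots,Z_K$ is within $\eta$ of the identity and $|\la Z_j,x_k\ra|\leq\eta$ for $j\geq k$. Let $\alpha_j=\la x,Z_j\ra$. Bessel's inequality for $x-x_k$ gives $\sum_{j\geq k}\alpha_j^2\leq1-q_k+O_K(\eta)$. By compactness, $\sum_k\sqrt{\ell_k}\alpha_k$ exceeds $E_K^s$ by at most a quantity that tends to zero with $\eta$. Part $(i)$ now follows from \eqref{expand}, \eqref{lip} and a union bound over a net, as in Proposition \ref{prop2}.

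For $(ii)$, take an optimal pair $(q,\alpha)$. Let $m_k=\alpha_0z_0+\dots+\alpha_kz_k$, where $z_0$ is an $\cF_0$-measurable standard Gaussian variable and $\alpha_0$ is chosen so that $\e m_K^2=1$. Then \eqref{lead} holds. The proof of Proposition \ref{prop4} applies, with a final normalization in place of rounding.

We turn to the limit. Let $\chi=(\xi'')^{-1/2}$, so that $\chi'=-\gamma^s$ and $(1/\chi)'=\xi''\gamma^s$. The choice $\alpha_k=\sqrt{\delta_{k+1}}$ is admissible, and $\sqrt{\delta_{k+1}}\geq\sqrt{\ell_{k+1}}\chi_{k+1}$ by the Cauchy-Schwarz inequality. So Lemma \ref{lem3} gives the required bound on the upper limit.

For the lower limit, take an optimal $(q,\alpha)$ and delete the steps with $q_k=0$. We have $2\sqrt{\ell_k}\alpha_k\leq\chi(q_k)\ell_k+\alpha_k^2/\chi(q_k)$. Since $1/\chi$ is nondecreasing, summation by parts gives $\sum_k\alpha_k^2/\chi(q_k)\leq\sum_k\delta_{k+1}/\chi(q_k)$. Therefore
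\begin{align*}
2\Big(\int_0^1\sqrt{\xi''}-E_K^s\Big)&\geq\int_{I_1}\sqrt{\xi''}+\int_{I_{K+1}}\sqrt{\xi''}+\sum_{k=1}^K\int_{I_k}\big(\chi(t)-\chi(q_k)\big)\xi''(t)\,dt\\
&\quad+\sum_{k=2}^{K+1}\int_{I_k}\Big(\frac1{\chi(t)}-\frac1{\chi(q_{k-1})}\Big)dt.
\end{align*}
All terms are nonnegative. This settles the case of quadratic $\xi$, where $\gamma^s=0$. Otherwise $\chi$ is strictly decreasing, and so $\max_k\delta_k\to0$. For $I_k\subset[1-T,T]$, each of the two integrals over $I_k$ equals $(\frac12+o(1))(\int_{I_k}\sqrt{\xi''\gamma^s})^2$. We conclude by the Cauchy-Schwarz inequality, as in \eqref{lower}.
\end{proof}

\begin{example}[the spherical SK model]\rm
For $\xi(u)=u^2/2$ the limit in Theorem \ref{thm5} is zero. Taking $\delta_k$ proportional to $\sin^2(\pi k/(K+2))$ and $\alpha_k=\sqrt{\delta_{k+1}}$ gives $E_K^s\geq\cos(\pi/(K+2))$, which is the rate $K^{-2}$ of the Lanczos method. For every spherical mixture that is not quadratic, $\gamma^s>0$ on $(0,1)$ and the rate is $1/K$.
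\end{example}

\end{document}
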